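\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\Diff}{\operatorname{Diff}}

\begin{document}

\title{Energy Barriers for the $L^{n/2}$ Norm of Curvature and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The Chern--Gauss--Bonnet theorem implies that the round metric on $S^4$ is an absolute minimum of the scale-invariant curvature energy
\begin{equation}\label{energy}
\cR(g)=\int_{M^n}|R|^{n/2}\,dV_g .
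\end{equation}
Here $R$ is the Riemann curvature tensor and $|R|^2=R_{ijkl}R^{ijkl}$. Berger proposed the minima of \eqref{energy} as the ``best'' metrics on a closed manifold, cf.\ [Br], [Le]. In odd dimensions the round metric is not a minimum, since shrinking the Hopf circles makes $\cR$ tend to $0$. Nevertheless, Maity [Ma] proved that for all $n\ge4$ it is a strict local minimum in the $C^{2,\alpha}$ topology, modulo scaling and diffeomorphisms.

Such a result does not show that a definite amount of energy is needed to leave the round metric. A $C^{2,\alpha}$ neighborhood can be left at arbitrarily small cost, and a bound on $\cR$ controls neither the diameter nor the volume of balls. In particular, it does not decide whether the sublevel sets of $\cR$ are connected. For the diameter functional under pointwise curvature bounds, Nabutovsky and Weinberger [NW] showed that sublevel sets are highly disconnected. Their method uses precompactness of these sets, which fails for \eqref{energy}.

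In this paper we prove that there is an energy barrier around the round metric in every dimension $n\ge 3$, and deduce that sublevel sets of $\cR$ on spheres are disconnected. To our knowledge, both questions were open.

Let $g_0$ be the metric of the unit sphere, $\sigma_n$ its volume, and $\cR_0=\cR(g_0)$. Let $\cM$ be the space of smooth metrics of volume $\sigma_n$ on $S^n$, with the $C^\infty$ topology, and set
$$\cM^\Lambda=\{g\in\cM:\ \cR(g)\le\Lambda\}.$$

\begin{theorem}\label{main}
For each $n\ge3$ there is $\varepsilon_n>0$ and a subset $\cB\subset\cM^{\cR_0+\varepsilon_n}$, containing $g_0$ and invariant under $\Diff(S^n)$, with the following properties.

{\rm (i)} (Barrier). $\cB$ is open and closed in $\cM^{\cR_0+\varepsilon_n}$.

{\rm (ii)} (Minimality). On $\cB$ one has $\cR\ge\cR_0$, with equality only for round metrics. The Sobolev constants of the metrics in $\cB$ are uniformly bounded.

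{\rm (iii)} If $n$ is odd or $n=4$, then $\cM^\Lambda/\Diff(S^n)$ is disconnected for all $\cR_0<\Lambda\le\cR_0+\varepsilon_n$.
\end{theorem}

Thus every path from a round sphere of odd dimension to a metric of smaller energy must first rise above the level $\cR_0+\varepsilon_n$. On $S^4$, there are metrics with energy arbitrarily close to the absolute minimum which are separated from the round metric by the same fixed barrier. No bound on the pointwise curvature, diameter or Sobolev constant is assumed along these paths.

The main issue is to exclude collapse along a path of low energy. We measure collapse by Perelman's entropy $\nu(g)$, recalled in \S2.1. Let $I_{ijkl}=g_{ik}g_{jl}-g_{il}g_{jk}$ be the curvature tensor of constant curvature $1$, and put
$$A=R-I,\qquad \alpha(g)=\|A\|_{L^{n/2}} .$$

\begin{theorem}\label{tool}
For $n\ge3$ there are constants $K_0=K_0(n)$ and $c_0=c_0(n)>0$ with the following property. For every $K<\infty$ there is $\delta=\delta(n,K)>0$ such that, if $g\in\cM$ satisfies
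\begin{equation}\label{hyp}
\nu(g)\ge-K,\qquad \alpha(g)\le\delta,
\end{equation}
then
\begin{equation}\label{improve}
\nu(g)\ge-K_0
\end{equation}
and
\begin{equation}\label{coercive}
\cR(g)-\cR_0\ge c_0\,\alpha(g)^{\max(2,\,n/2)} .
\end{equation}
\end{theorem}

The point is that $K_0$ does not depend on $K$. On a low sublevel set, both inequalities in \eqref{hyp} therefore improve themselves. A similar device, in which a weak scale-invariant bound is used to prove a stronger one, is applied to volume ratios by Anderson in [An2, \S2.3].

If one does not divide by diffeomorphisms, the barrier gives further components, also in even dimensions. Let $\Theta_{m}$ be the group of homotopy $m$-spheres.

\begin{theorem}\label{many}
The constant $\varepsilon_n$ may be chosen so that, for $n\ge5$ and $\cR_0<\Lambda\le\cR_0+\varepsilon_n$, the set $\cM^\Lambda$ has at least $|\Theta_{n+1}|$ components. For these $\Lambda$, the set $\cM^\Lambda$ is disconnected in every dimension $n\ge3$, except possibly $n=60$.
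\end{theorem}

We do not know whether Theorem \ref{main}(iii) holds in even dimensions $n\ge6$, and the constant $\varepsilon_n$ is not made explicit.

We comment briefly on related work. Smoothing by Ricci flow under a Sobolev inequality and a small $L^{n/2}$ norm of curvature goes back to D.~Yang [Ya]. Chen, Wei and Ye [CWY] obtained space form theorems from $L^{n/2}$ pinching relative to the Sobolev constant, and \S2.1 is a version of these arguments. In dimension 4, Streets [St] proved that the gradient flow of $\cR$ converges to a spherical space form when the Yamabe constant is positive and the trace-free curvature is small in $L^2$. What is new here is the estimate \eqref{improve}, the inequality \eqref{coercive} under a purely integral hypothesis, and their consequences for the sublevel sets. For $n=3$, the exponent $3/2$ also lies outside the range treated in [Ma].

Theorem \ref{tool} is proved in \S2. Theorems \ref{main} and \ref{many} are proved in \S3.

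\section{Entropy and Energy Estimates.}

This section contains the proof of Theorem \ref{tool}. In \S2.1 we smooth the metric by Ricci flow. The estimate \eqref{improve} is proved in \S2.2, and \eqref{coercive} in \S2.3.

Throughout, $s$ is the scalar curvature, $\bar s$ its mean value and $z$ the trace-free Ricci curvature. We write $p=n/2$, $2^*=2n/(n-2)$ and $\|u\|_{H^1}^2=\int|\nabla u|^2+u^2$. Positive constants $C$ and $c$ depend only on $n$ and $K$, while $c_n$ depends only on $n$. We assume \eqref{hyp}, abbreviate $\alpha=\alpha(g)$, and decrease $\delta\le 1$ finitely many times. If $\alpha=0$ then $g$ is round, so we may suppose $\alpha>0$.

\medskip

{\bf \S 2.1.}
For $\int u^2=1$ and $\tau>0$, let
$$\cF(u)=\int 4|\nabla u|^2+su^2,\qquad \cN(u)=\int u^2\log u^2,$$
$$\cW(g,u,\tau)=\tau\cF(u)-\cN(u)-\tfrac n2\log(4\pi\tau)-n .$$
Perelman's invariants are $\mu(g,\tau)=\inf_u\cW(g,u,\tau)$ and $\nu(g)=\inf_\tau\mu(g,\tau)$. The first infimum is attained by a smooth positive function [Ro]. The functional $\nu$ is invariant under scaling and diffeomorphisms, and is non-decreasing along the Ricci flow [Pe]. It is finite at $g_0$. If $\nu(g)>-\infty$, then $\cF>0$, and minimizing in $\tau$ gives
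\begin{equation}\label{nu}
\nu(g)=\inf_u\big[\tfrac n2\log\cF(u)-\cN(u)\big]-\tfrac n2\log(2\pi en).
\end{equation}
Jensen's inequality for the measure $u^2dV$ gives
\begin{equation}\label{jensen}
-2\log\|u\|_1\le\cN(u)\le\tfrac n2\log\|u\|_{2^*}^2 .
\end{equation}

\begin{lemma}\label{sob}
There are $\delta_1>0$ and $C_S<\infty$, depending only on $n$ and $K$, such that any $g\in\cM$ with $\nu(g)\ge-K$ and $\alpha(g)\le\delta_1$ satisfies
\begin{equation}\label{sobolev}
\|u\|_{2^*}^2\le C_S\|u\|_{H^1}^2,\qquad \int4|\nabla u|^2+su^2\ge\|u\|_{H^1}^2
\end{equation}
for all $u\in H^1$.
\end{lemma}

\begin{proof}
Let $B<\infty$ be the best constant in the first inequality for the given metric. Since $|s-n(n-1)|\le c_n|A|$, H\"older's inequality gives $\cF(u)\le c_n(1+\alpha B)\|u\|_{H^1}^2$. Together with \eqref{nu} and the first inequality of \eqref{jensen}, this gives the Nash inequality
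$$\|u\|_2^{2+4/n}\le C(1+\alpha B)\,\|u\|_{H^1}^2\|u\|_1^{4/n}.$$
A Nash inequality implies the corresponding Sobolev inequality, with the constant multiplied by a factor depending only on $n$, cf.\ [BCLS]. Hence $B\le C(1+\alpha B)$, so $B\le 2C$ when $\alpha$ is small. The second inequality follows from the first and from $s\ge n(n-1)-c_n|A|$.
\end{proof}

Let $g(t)$ be the volume-normalized Ricci flow
$$\partial_tg=-2Ric+\tfrac2n\bar s\,g,\qquad g(0)=g .$$

\begin{lemma}\label{smooth}
The flow exists on $[0,1]$, each $g(t)$ satisfies \eqref{sobolev}, and
\begin{equation}\label{flowest}
\|A(t)\|_{n/2}\le C\alpha,\qquad \sup|A(t)|\le C\alpha/t .
\end{equation}
\end{lemma}

\begin{proof}
In an evolving orthonormal frame, $\partial_tR=\Delta R+Q(R)-\frac2n\bar sR$, where $Q$ is quadratic and $Q(I)=2(n-1)I$. Set
$$\phi=(|A|^2+\alpha^2)^{1/2},\qquad b(t)=\|\phi(t)\|_p,$$
where $\alpha$ is the value at $t=0$. Since $|\bar s-n(n-1)|\le c_nb$, we have
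\begin{equation}\label{phi}
\partial_t\phi\le\Delta\phi+c_n(1+\phi)(\phi+b),\qquad |\partial_t\log dV|\le c_n(\phi+b).
\end{equation}
The entropy stays above $-K$. Thus \eqref{sobolev} holds as long as $b\le\min(\delta_1,1)$, and during this time
$$\frac{d}{dt}\int\phi^p\le-\frac{4(p-1)}p\int|\nabla\phi^{p/2}|^2+c_n\int\phi^{p+1}+c_nb^p .$$
Now $\int\phi^{p+1}\le bC_S\|\phi^{p/2}\|_{H^1}^2$. So there is $\delta_2(n,K)\le\min(\delta_1,1)$ such that $(b^p)'\le Cb^p$ while $b\le\delta_2$. Since $b(0)\le c_n\alpha$, continuity shows that $b(t)\le C\alpha<\delta_2$ for all $t\le1$ at which the flow is defined.

Suppose the flow is defined on $[0,T]$, with $T\le1$. Let $t_1$ maximize $t\sup\phi(t)$ on $[0,T]$, and put $P=\sup\phi(t_1)$ and $\theta=\min(t_1/2,1/P)$. On $[t_1-\theta,t_1]$ one has $\phi\le2P$, and also $b\le C\alpha\le C\phi$. Hence \eqref{phi} gives
$$\partial_t\phi\le\Delta\phi+C\theta^{-1}\phi,\qquad|\partial_t\log dV|\le C\theta^{-1}$$
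there. Parabolic Moser iteration uses only these two bounds and \eqref{sobolev}, cf.\ [Ya]. It yields
$$P\le C\theta^{-1}\sup b\le C\alpha/\theta .$$
For small $\alpha$ this excludes $\theta=1/P$. Thus $t_1P\le C\alpha$, which is the second estimate in \eqref{flowest}. In particular, the curvature does not blow up at any time $t\le1$.
\end{proof}

\begin{corollary}\label{close}
Fix $t_0\in(0,1]$, an integer $m$ and $\varepsilon>0$. If $\alpha$ is sufficiently small, depending on these, $n$ and $K$, then there is a diffeomorphism $\varphi$ with $\|\varphi^*g(t_0)-g_0\|_{C^m}\le\varepsilon$.
\end{corollary}

\begin{proof}
Consider a sequence of initial metrics with $\alpha\to0$. By \eqref{flowest}, the sectional curvatures on $[t_0/2,t_0]$ tend uniformly to $1$. Shi's estimates bound all derivatives of the curvature at time $t_0$. Since $S^n$ is simply connected, Klingenberg's estimate for strictly quarter-pinched metrics bounds the injectivity radius from below. So a subsequence converges smoothly, modulo diffeomorphisms, to a metric of curvature $1$ on $S^n$.
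\end{proof}

{\bf \S 2.2.}
We now prove \eqref{improve}. Monotonicity of $\nu$ goes in the wrong direction for this. Instead, we show that the entropy at scale $\tau$ increases very little up to time $\min(\tau,1)$. At that time it has a lower bound which depends only on $n$.

Fix $\tau$ with $\mu(g,\tau)<0$, since other values of $\tau$ need no argument. Set
$$m(t)=\mu(g(t),\tau),\qquad T=\min(\tau,1).$$
The function $m$ is continuous. By \eqref{jensen} and \eqref{sobolev},
$$\cW(g,u,\tau)\ge y-\tfrac n2\log(4\pi C_Sy)-n,\qquad y=\tau\|u\|_{H^1}^2\ge\tau .$$
Since $m(0)<0$, it follows that
\begin{equation}\label{tau}
\tau\le C .
\end{equation}

\medskip

{\bf Step 1. (Estimates for minimizers).}

Let $0<t\le T$ be a time with $m(t)\le0$, and let $u$ be a minimizer for $\mu(g(t),\tau)$. For a tensor $h$, write $\|h\|_u^2=\int|h|^2u^2$. We claim that
\begin{equation}\label{weighted}
\|A\|_u\le C\alpha\,t^{-1/3}\tau^{-2/3}.
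\end{equation}

The function $v=(4\pi\tau)^{n/4}u$ satisfies $\int v^2=(4\pi\tau)^{n/2}$ and
$$\tau(-4\Delta v+sv)=(2\log v+n+m(t))\,v\le c_n(1+v^{2/n})\,v .$$
Let $r\ge2$ and $w=v^{r/2}$. Multiplying by $v^{r-1}$ and integrating gives
$$\tau\int\Big(\frac{16(r-1)}{r^2}|\nabla w|^2+sw^2\Big)\le c_n\int(1+v^{2/n})w^2 .$$
We use only finitely many values of $r$, depending on $n$. For these, and for small $\alpha$, the left side is at least $c\tau\|w\|_{2^*}^2$, by \eqref{sobolev} and \eqref{flowest}. On the right side, H\"older's inequality gives
$$\int v^{2/n}w^2\le\Big(\int v^2\Big)^{1/n}\|w\|_{2n/(n-1)}^2\le c_n\tau^{1/2}\|w\|_2\|w\|_{2^*}.$$
Hence $\tau\|w\|_{2^*}^2\le C\|w\|_2^2$. This shows that the bound $\int v^r\le C\tau^{n/2}$ passes from the exponent $r$ to $rn/(n-2)$.

Let $q=3n/4>2$. Starting at $r=2$, iterating and interpolating, we obtain this bound for $r=2q/(q-2)$. Therefore
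$$\|A\|_u^2\le C\tau^{-n/2}\|A\|_q^2\,\tau^{\frac n2(1-\frac2q)}=C\tau^{-4/3}\|A\|_q^2 .$$
By \eqref{flowest}, $\|A\|_q\le\|A\|_\infty^{1/3}\|A\|_{n/2}^{2/3}\le C\alpha t^{-1/3}$. This proves \eqref{weighted}.

\medskip

{\bf Step 2. (Variation of the entropy).}

With $t$ and $u$ as above, write $v^2=e^{-f}$ and
$$N=Ric+\nabla^2f-\frac{1}{2\tau}g(t).$$
Vary the metric in a direction $h$, and vary $u$ so that $u^2dV$ stays fixed. The derivative of $\cW$ is then $-\tau\int\langle N,h\rangle u^2$, cf.\ [Pe]. Since $\mu$ is an infimum, this bounds the upper right derivative of $\mu$ in the direction $h$.

Apply this to the pullbacks of the metric by the flows of $\pm\nabla f$, along which $\mu$ is constant. One obtains $\int\langle N,\nabla^2f\rangle u^2=0$, and hence
$$\|N\|_u\le\Big\|Ric-\frac1{2\tau}g(t)\Big\|_u\le c_n(1+\tau^{-1}+\|A\|_u)\le Ct^{-1/3}\tau^{-2/3}.$$
The last inequality uses \eqref{weighted}, \eqref{tau} and $t\le\tau$. In the same way, $|\partial_tg|\le C(|A|+\alpha)$ gives $\|\partial_tg\|_u\le C\alpha t^{-1/3}\tau^{-2/3}$. Consequently, the upper right derivative of $m$ satisfies
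$$\frac{d}{dt}^{+}m(t)\le\tau\|N\|_u\|\partial_tg\|_u\le C\alpha\,t^{-2/3}\tau^{-1/3}$$
whenever $m(t)\le0$. Integrate up to the first zero of $m$ in $[0,T]$, or up to $T$ if there is none. Since $T\le\tau$, we obtain
\begin{equation}\label{back}
m(0)\ge\min(0,m(T))-C\alpha .
\end{equation}

\medskip

{\bf Step 3. (A universal bound at time $T$).}

We claim that for small $\alpha$, the metric $g(T)$ satisfies
\begin{equation}\label{geom}
|\sec|\le2/T,\qquad \operatorname{inj}\ge\sqrt T .
\end{equation}
By \eqref{flowest}, $|\sec-1|\le C_1\alpha/T$ with $C_1=C_1(n,K)$, which gives the first bound.

Put $\rho=(1+C_1\alpha/T)^{-1/2}\le1$, so that $|\sec|\le\rho^{-2}$. The Sobolev inequality \eqref{sobolev} implies that balls of radius $r\le1$ have volume at least $cr^n$, cf.\ [He]. The Cheeger--Gromov--Taylor estimate [CGT] then gives $\operatorname{inj}\ge c_1\rho$, with $c_1=c_1(n,K)>0$. Take $\delta$ so small that $C_1\delta\le c_1^2/4$.

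If $T\le c_1^2/2$, then $T+C_1\alpha\le c_1^2$, which is the inequality $c_1\rho\ge\sqrt T$. If $T\ge c_1^2/2$, then $\frac12\le\sec\le\frac32$, and Klingenberg's estimate gives $\operatorname{inj}\ge\pi\sqrt{2/3}>1$. This proves \eqref{geom}.

The bounds \eqref{geom} do not involve $K$. A closed manifold with $|\sec|\le2$ and $\operatorname{inj}\ge1$ satisfies a Sobolev inequality whose constant depends only on $n$, cf.\ [He]. After rescaling, this gives
$$\|u\|_{2^*}^2\le c_n\int\big(|\nabla u|^2+T^{-1}u^2\big)$$
for $g(T)$.

If $\tau\le1$, then $T=\tau$ and $\tau s\ge-2n(n-1)$. With $y=\tau\int|\nabla u|^2$, \eqref{jensen} gives
$$\cW(g(T),u,\tau)\ge4y-\tfrac n2\log\big(4\pi c_n(y+1)\big)-n-2n(n-1).$$
If $\tau>1$, then $T=1$ and $s\ge1$. With $y=\tau\|u\|_{H^1}^2$,
$$\cW(g(T),u,\tau)\ge y-\tfrac n2\log(4\pi c_ny)-n .$$
In both cases the right side has a lower bound depending only on $n$. Take $C\delta\le1$ in \eqref{back}. All the restrictions on $\delta$ are independent of $\tau$, so \eqref{improve} follows. \qed

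\medskip

{\bf \S 2.3.}
It remains to prove \eqref{coercive}. Let $\beta=p|I|^{p-2}$, and define
$$\cD(A)=|I+A|^p-|I|^p-\beta\langle I,A\rangle,\qquad \cS(g)=\int\big(s-n(n-1)\big)dV .$$
By convexity, $\cD\ge0$. Since $\langle I,R\rangle=2s$, every $g\in\cM$ satisfies
\begin{equation}\label{split}
\cR(g)-\cR_0=\int\cD(A)\,dV+2\beta\,\cS(g).
\end{equation}
The term $\cS$ can be negative, and we must show that it is dominated by $\int\cD$. For smooth perturbations this follows from the classical second variation formula.

\begin{lemma}\label{second}
If $g\in\cM$ is sufficiently close to $g_0$ in $C^5$, then $\cS(g)\ge-\frac1{2n}\int|z|^2$.
\end{lemma}

\begin{proof}
By Ebin's slice theorem [Eb], we may suppose that $g=g_0+h$, where $h$ is divergence-free and small in $C^2$. All operators and norms in this proof are those of $g_0$. Write
$$h=k+fg_0+\mathcal L_Xg_0,$$
where $k$ is divergence-free and trace-free, and $f$ is orthogonal to the first spherical harmonics, cf.\ [Be, 4.57]. Let $\bar f$ be the mean value of $f$, and $L=\nabla^*\nabla+2$.

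The metric $g_0$ is critical for the normalized total scalar curvature. By [Be, 4.60], its Hessian in the direction $h$ is
$$-\tfrac12\langle Lk,k\rangle+\tfrac{(n-1)(n-2)}2\int\big(|\nabla f|^2-n(f-\bar f)^2\big)\ \ge\ -\tfrac12\langle Lk,k\rangle .$$
Hence
\begin{equation}\label{taylor}
\cS(g)\ge-\tfrac14\langle Lk,k\rangle-c_n\|h\|_{C^2}\|h\|_{H^2}^2 .
\end{equation}

The linearization of $z$ is
$$z'(h)=\tfrac12Lk-\tfrac{n-2}2\nabla_0^2f,$$
where $\nabla_0^2$ is the trace-free Hessian. The two terms are $L^2$-orthogonal. Commuting derivatives gives $\int\nabla_ik_{jl}\nabla_jk_{il}=-n\int|k|^2$. The full symmetrization of $\nabla k$ has squared norm $\frac13(|\nabla k|^2+2\nabla_ik_{jl}\nabla_jk_{il})\ge0$. It follows that $L\ge2n+2$ on such tensors $k$, and so
\begin{equation}\label{gap}
\tfrac14\langle Lk,k\rangle\le\frac1{2n+2}\|z'(h)\|_2^2 .
\end{equation}

If $\Delta f=-\lambda f$, then $\|\nabla_0^2f\|_2^2=\frac{n-1}n\lambda(\lambda-n)\|f\|_2^2$. Thus
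$$\|k\|_{H^2}+\|f-\bar f\|_{H^2}\le c_n\|z'(h)\|_2 .$$
The divergence condition is an elliptic equation for $X$, and gives $\|\mathcal L_Xg_0\|_{H^2}\le c_n\|f-\bar f\|_{H^2}$. The volume normalization gives $|\bar f|\le c_n\|h\|_2^2$. For small $h$ we conclude that $\|h\|_{H^2}\le c_n\|z'(h)\|_2$. Finally, $\|z-z'(h)\|_2\le c_n\|h\|_{C^2}\|h\|_{H^2}$. So \eqref{taylor} and \eqref{gap} give
$$\cS(g)\ge-\Big(\frac1{2n+2}+c_n\|h\|_{C^2}\Big)\int|z|^2,$$
which proves the lemma.
\end{proof}

We transfer Lemma \ref{second} to the initial metric along the flow. When $n=3$, the energy does not control $\int|z|^2$. We therefore use, in all dimensions, the function
$$\Psi(x)=\tfrac43\eta^2\big((1+x^2/\eta^2)^{3/4}-1\big),$$
where $\eta=\eta(n)>0$ is chosen below. One has $\Psi'=2x(1+x^2/\eta^2)^{-1/4}$, $x\Psi'\le2\Psi$ and $\Psi'\le2x\Psi''$. It follows that
\begin{equation}\label{psi}
\Psi\le\min\big(x^2,\tfrac43\eta^{1/2}x^{3/2}\big),\qquad x^2\le\big(1+(x/\eta)^{1/2}\big)\Psi,\qquad(\Psi')^2\le4\Psi\Psi'' .
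\end{equation}

\begin{lemma}\label{pointwise}
If $\eta$ is sufficiently small, then every algebraic curvature tensor $R=I+A$ satisfies
$$\cD(A)\ge\frac{2\beta}{n-1}\Psi(|z|).$$
\end{lemma}

\begin{proof}
Let $A_I$ be the component of $A$ along $I$, and $W$ the Weyl curvature. Taylor's formula gives
$$\cD(A)=\frac\beta2\Big((p-1)|A_I|^2+\frac4{n-2}|z|^2+|W|^2\Big)+O(|A|^3).$$
The quadratic form is positive definite. So there is $a_0(n)>0$ such that $\cD\ge\frac{2\beta}{n-1}|z|^2$ for $|A|\le a_0$, and the claim follows there from $\Psi\le x^2$.

For $|A|\ge a_0$, strict convexity and $p\ge3/2$ give $\cD\ge c_n^{-1}|A|^{3/2}$. On the other hand, $\Psi(|z|)\le c_n\eta^{1/2}|A|^{3/2}$. It suffices to take $\eta$ small.
\end{proof}

\begin{lemma}\label{transfer}
Under the hypothesis \eqref{hyp}, with $\delta$ sufficiently small,
$$\cS(g)\ge-\frac1n\int\Psi(|z|)\,dV .$$
\end{lemma}

\begin{proof}
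Along the flow, let $\psi=\Psi(|z|)$ and $J(t)=\int\psi$. The tensor $z$ satisfies a linear equation of the form $\partial_tz=\Delta z+R*z-\frac2n\bar sz$. Hence
$$\partial_t|z|\le\Delta|z|+C(1+|A|)|z|$$
in the weak sense. Using $x\Psi'\le2\Psi$ and the last inequality of \eqref{psi}, we obtain
$$J'\le-\int|\nabla\psi^{1/2}|^2+CJ+C\int|A|\psi\le-\tfrac12\|\psi^{1/2}\|_{H^1}^2+CJ .$$
The term $\int|A|\psi$ was absorbed by means of \eqref{sobolev} and \eqref{flowest}. Thus
\begin{equation}\label{J}
J(t)\le e^{Ct}J(0),\qquad\int_0^1\|\psi^{1/2}\|_{H^1}^2\,dt\le CJ(0).
\end{equation}
By \eqref{psi}, H\"older's inequality and \eqref{sobolev},
$$\int|z|^2\le J+C\int|A|^{1/2}\psi\le J+C\alpha^{1/2}\|\psi^{1/2}\|_{H^1}^2 .$$

The total scalar curvature evolves by
$$\frac d{dt}\cS=2\int|z|^2-\frac{n-2}n\int(s-\bar s)^2\le2\int|z|^2 .$$
For $0<t_0\le1$, integration and \eqref{J} give
\begin{equation}\label{early}
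\cS(g)\ge\cS(g(t_0))-C(t_0+\alpha^{1/2})J(0).
\end{equation}
If $\alpha$ is small, depending on $t_0$, then Corollary \ref{close} allows us to apply Lemma \ref{second} to $g(t_0)$. By \eqref{psi}, \eqref{J} and the pointwise bound in \eqref{flowest},
\begin{equation}\label{late}
\cS(g(t_0))\ge-\frac1{2n}\big(1+C(\alpha/t_0)^{1/2}\big)e^{Ct_0}J(0).
\end{equation}
The lemma follows from \eqref{early} and \eqref{late}, on choosing first $t_0$ and then $\delta$ small.
\end{proof}

\noindent{\bf Proof of Theorem \ref{tool}.}
The estimate \eqref{improve} was proved in \S2.2. Lemmas \ref{pointwise} and \ref{transfer} give $2\beta\cS(g)\ge-\frac{n-1}n\int\cD$. By \eqref{split},
$$\cR(g)-\cR_0\ge\frac1n\int\cD(A)\,dV .$$
If $n\ge4$, then $\cD\ge c_n^{-1}|A|^{n/2}$, and \eqref{coercive} follows. If $n=3$, then $\cD\ge c_n^{-1}|A|^2(1+|A|)^{-1/2}$, and
$$\alpha^{3/2}\le\Big(\int|A|^2(1+|A|)^{-1/2}\Big)^{3/4}\Big(\int(1+|A|)^{3/2}\Big)^{1/4}.$$
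The last factor is bounded since $\alpha\le1$. Hence $\int\cD\ge c_n^{-1}\alpha^2$, which is \eqref{coercive}. \qed

\section{Applications to Sublevel Sets.}

In \S3.1 we construct the set $\cB$ and prove Theorem \ref{main}. In \S3.2 we distinguish components within $\cB$ and prove Theorem \ref{many}.

\medskip

{\bf \S 3.1.}
Increase $K_0$ if necessary, so that $\nu(g_0)\ge-K_0$. Fix $K=K_0+1$ and any positive $\delta\le\delta(n,K)$. Set
$$\varepsilon_n=c_0(\delta/2)^{\max(2,\,n/2)},\qquad
\cB=\{g\in\cM^{\cR_0+\varepsilon_n}:\ \nu(g)\ge-K,\ \alpha(g)\le\delta\}.$$
This set contains $g_0$ and is invariant under diffeomorphisms.

\medskip

\noindent{\bf Proof of Theorem \ref{main}.}
Statement (ii) follows from \eqref{coercive} and Lemma \ref{sob}.

For (i), note that $\alpha$ is continuous, and that $\nu$ is upper semicontinuous, being an infimum of continuous functions. Hence $\cB$ is closed. By Theorem \ref{tool}, each $g\in\cB$ satisfies the stronger bounds
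\begin{equation}\label{strict}
\nu(g)\ge-K+1,\qquad\alpha(g)\le\delta/2 .
\end{equation}
To see that $\cB$ is open, it therefore suffices to check that $\nu$ is lower semicontinuous at $g$.

Let $g'\to g$ in $C^2$. The map $u\mapsto u'=u\,(dV_g/dV_{g'})^{1/2}$ identifies the unit spheres of the two $L^2$ spaces. Uniformly in $u$,
$$|\cN_{g'}(u')-\cN_g(u)|=o(1),\qquad|\cF_{g'}(u')-\cF_g(u)|\le o(1)\|u\|_{H^1}^2\le o(1)\cF_g(u),$$
where the last inequality is \eqref{sobolev}. By \eqref{nu}, $\nu(g')\ge\nu(g)-o(1)$. This proves (i).

For (iii), we must show that $\cM^\Lambda\setminus\cB$ is non-empty for every $\Lambda>\cR_0$. The images of $\cM^\Lambda\cap\cB$ and $\cM^\Lambda\setminus\cB$ then separate the quotient.

If $n$ is odd, shrink the Hopf circles of $g_0$. The curvature stays bounded and the volume tends to $0$, so $\cR\to0$. Rescaling gives metrics in $\cM$ with $\cR<\cR_0$. By (ii), these do not lie in $\cB$.

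For $n=4$ we use a gluing with the Riemannian Schwarzschild metric, of the kind introduced in [An1]. Let $\zeta$ be a smooth cutoff function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For large $L$, consider
$$V\,d\theta^2+V^{-1}dr^2+r^2g_{S^2},\qquad V=1-\frac{\zeta(r/L)}r,\qquad1\le r\le3L,\quad\theta\in\mathbb R/4\pi\mathbb Z .$$
This is a smooth metric on $D^2\times S^2$. It is Ricci-flat for $r\le L$, and agrees with the flat metric on $S^1\times\mathbb R^3$ for $r\ge2L$.

Fix a metric $\gamma$ on $S^3$ which contains a flat ball of radius $4$, and let $D^3$ be the complement of the concentric ball of radius $3$. Attach $(S^1\times D^3,\,d\theta^2+L^2\gamma)$ along $r=3L$. This gives a smooth metric $g_L$ on
$$(D^2\times S^2)\cup(S^1\times D^3)=S^4 .$$
Outside $\{r\le L\}$, the curvature is $O(L^{-2})$ and the volume is $O(L^3)$. Hence $\int|Ric|^2=O(L^{-1})$. By the Chern--Gauss--Bonnet formula,
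$$\cR(g_L)=32\pi^2\chi(S^4)+4\int|z|^2\longrightarrow64\pi^2=\cR_0 .$$

Now rescale $g_L$ to volume $\sigma_4$. If a sequence of these metrics with $L\to\infty$ belonged to $\cB$, then \eqref{coercive} would give $\alpha(g_L)\to0$, and so $\int s^2\to144\,\sigma_4$. But $\int s^2$ is scale-invariant and tends to $0$. Thus $g_L\in\cM^\Lambda\setminus\cB$ for large $L$. \qed

\begin{corollary}
Let $M=S^n/\Gamma$ be a spherical space form, $n\ge3$. Any continuous path of metrics on $M$ from the round metric to a metric of smaller energy contains a metric with $\cR>(\cR_0+\varepsilon_n)/|\Gamma|$.
\end{corollary}

\begin{proof}
Lift the path to $S^n$, which multiplies $\cR$ by $|\Gamma|$, and normalize the volume. The lifted path starts in $\cB$ and ends outside $\cB$, so it must leave $\cM^{\cR_0+\varepsilon_n}$.
\end{proof}

\begin{remark}
For large $L$, no continuous deformation of $g_L$ which does not increase $\cR$ can approach a round metric, even modulo diffeomorphisms and scaling. This applies in particular to the gradient flow of $\cR$. So in the convergence theorem of [St], the hypotheses cannot be replaced by the assumption that $\cR$ is close to its minimum on $S^4$.
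\end{remark}

{\bf \S 3.2.}
Every round metric $\gamma\in\cM$ has the form $\varphi^*g_0$, where $\varphi$ lies in the group $\Diff^+(S^n)$ of orientation-preserving diffeomorphisms. The map $\varphi$ is unique up to composition with $SO(n+1)$. Hence $\gamma$ determines a class
$$[\gamma]=[\varphi]\in\pi_0\Diff^+(S^n),$$
and every class occurs.

\begin{lemma}\label{isotopy}
There is $\kappa=\kappa(n)\in(0,1)$ such that round metrics with $\|\gamma'-\gamma\|_{C^2(\gamma)}\le\kappa$ satisfy $[\gamma']=[\gamma]$.
\end{lemma}

\begin{proof}
We may assume $\gamma=g_0$. If $\varphi_i^*g_0\to g_0$ in $C^2$, then the first and second derivatives of $\varphi_i$ are bounded. So a subsequence converges in $C^1$ to an element of $SO(n+1)$. A diffeomorphism which is $C^1$-close to such an element is isotopic to it.
\end{proof}

\noindent{\bf Proof of Theorem \ref{many}.}
Choose $\kappa'=\kappa'(n)>0$ so small that any two round metrics within $C^2$ distance $2\kappa'$ of a common metric satisfy the hypothesis of Lemma \ref{isotopy}. Distances are measured here with respect to the round metrics. By Corollary \ref{close}, the constant $\delta$ in \S3.1 may be chosen so that, for every $g\in\cB$, the metric $g(1)$ is within distance $\kappa'$ of a round metric $\gamma$. Define
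$$\Phi:\cB\to\pi_0\Diff^+(S^n),\qquad\Phi(g)=[\gamma].$$
By Lemma \ref{isotopy}, this does not depend on the choice of $\gamma$. The metric $g(1)$ depends continuously on $g$ in the $C^\infty$ topology, so the same lemma shows that $\Phi$ is locally constant.

Round metrics are fixed by the flow. Hence $\Phi$ is surjective on $\cB\cap\cM^\Lambda$, which is open and closed in $\cM^\Lambda$. For $n\ge5$, Cerf's theorem [Ce] gives $\pi_0\Diff^+(S^n)\cong\Theta_{n+1}$. This proves the first statement.

If $n$ is odd or $n=4$, then $\cM^\Lambda$ is disconnected by Theorem \ref{main}(iii). By Wang and Xu [WX], the only odd-dimensional spheres with a unique smooth structure are $S^1$, $S^3$, $S^5$ and $S^{61}$. Thus $\Theta_{n+1}\ne0$ for every even $n\ge6$ other than $60$, which completes the proof. \qed

\end{document}
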